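\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarksnumbered, colorlinks, plainpages]{hyperref}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Riemann data for the Boltzmann equation]{Global solutions to the hard-sphere Boltzmann equation in 1D for Riemann data of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

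\begin{abstract}
We prove that the hard-sphere Boltzmann equation on the line is globally well-posed for Riemann data joining two arbitrary Maxwellians. More generally, we allow any perturbation of finite relative entropy, bounded with a polynomial velocity weight, of a local Maxwellian of arbitrarily large total variation. When the temperatures at the two ends differ, the $H$-theorem provides no a priori bound. We replace it by a free energy inequality which loses only the square root of the logarithm of the supremum norm, and we recover this loss from bilinear estimates given by a div-curl lemma. The proof uses neither smallness nor decay in time.
\end{abstract}

\maketitle

\section{Introduction}

Since Caflisch and Nicolaenko \cite{CN} constructed weak shock profiles, the Boltzmann equation with different Maxwellians at $x=\pm\infty$ has been studied extensively. The literature covers the stability of shock profiles \cite{LY}, rarefaction waves \cite{LYYZ} and contact waves \cite{HXY}, as well as the Riemann problem and its fluid limit \cite{Yu,HWWY,CKK}. These results concern solutions that stay close to a local Maxwellian. The experiment behind them is the shock tube, in which a membrane between two gases in equilibrium is removed, and it is not of this kind unless the two states are close. To our knowledge it has been open whether this problem has a global solution for general states. This is so even for the renormalized solutions of DiPerna and Lions \cite{DL}, whose theory allows a single Maxwellian at infinity \cite{Lions}.

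The large data theory in one space dimension goes back to the work of Tartar \cite{Tartar} and Bony \cite{Bony} on discrete velocity models. For truncated collision kernels, global solutions were obtained by Arkeryd \cite{Arkeryd}, Cercignani \cite{Cer95}, Biryuk, Craig and Panferov \cite{BCP}, and Wynter \cite{Wynter}; see \cite{Cer05} for weak solutions without truncation. The closest result to ours is the very recent one of Zhu \cite{Zhu}, who proved the propagation of pointwise bounds, and hence global well-posedness, for hard spheres with large data. As far as we know, this theory has been confined to situations where the $H$-theorem bounds the entropy a priori. A shock tube whose two ends have different temperatures is not such a situation: the ends are infinite heat reservoirs, and the heat which passes between them feeds the relative entropy.

In this paper we solve the Riemann problem for arbitrary Maxwellian end states. We follow the strategy that Zhang and Zhou \cite{ZZ} used for quasilinear wave equations, in which decay in time is replaced by space-time bilinear estimates, obtained by pairing two balance laws through a div-curl lemma (see also \cite{WZ}).

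We study the Cauchy problem
\begin{equation}\label{B}
\begin{cases}
\pa_t f+v_1\pa_x f=Q(f,f), & t\ge0,\ x\in\R,\ v\in\R^3,\\
f|_{t=0}=f_0\ge 0,
\end{cases}
\end{equation}
with the hard-sphere collision operator
\begin{equation}
Q(f,f)(v)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|\,(f'f'_*-ff_*)\dd\sigma\dd v_* .
\end{equation}
Here $\mathrm{d}\sigma$ is the uniform probability measure, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
$$v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v'_*=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .$$
Let $X_k$ be the space of Borel functions for which
$$\|f\|_k:=\sup_{x,v}\,\jp{v}^k|f(x,v)|<\infty,\qquad \jp v=(1+|v|^2)^{\frac12}.$$
By a solution in $X_k$ we mean a nonnegative Borel function, bounded in $X_k$ on compact time intervals, which satisfies \eqref{B} in integrated form along every characteristic. For a state $U=(\varrho,u,\vartheta)\in(0,\infty)\times\R^3\times(0,\infty)$ we write
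$$M_U(v)=\frac{\varrho}{(2\pi\vartheta)^{3/2}}\,e^{-\frac{|v-u|^2}{2\vartheta}},\qquad \eta(f|M)=f\log\frac fM-f+M\ge0 .$$

The obstruction can be seen by differentiating the relative entropy with respect to a local Maxwellian $M_{U(x)}$. The result contains the term
\begin{equation}\label{heat}
\frac12\int_\R \Big(\frac1\vartheta\Big)'\int_{\R^3}v_1|v|^2f\dd v\dd x ,
\end{equation}
and the third moment is not controlled by the relative entropy. Estimating it by interpolation costs a positive power of $\|f\|_k$. On the other hand, the pointwise estimates bound $\|f\|_k$ only by an exponential of a power of the entropy, so the two inequalities do not close. Our main result overcomes this difficulty.

\begin{theorem}\label{main}
Let $k>7$, and let $U_0=(\varrho_0,u_0,\vartheta_0)$ be a function on $\R$ of finite total variation with $\inf\varrho_0>0$ and $\inf\vartheta_0>0$. Set
$$H(f):=\int_\R\int_{\R^3}\eta\big(f\,|\,M_{U_0(x)}\big)\dd v\dd x .$$
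If $f_0\ge 0$ satisfies
\begin{equation}
\|f_0\|_k<\infty,\qquad H(f_0)<\infty,
\end{equation}
then \eqref{B} has a unique global solution in $X_k$, and
\begin{equation}\label{growth}
H(f(t))\le C(1+t)^4,\qquad \|f(t)\|_k\le \exp\big(C(1+t)^6\big),
\end{equation}
where $C$ depends only on $k$, $U_0$ and upper bounds for $\|f_0\|_k$ and $H(f_0)$. For any $T>0$, two such solutions $f,\tilde f$ satisfy
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|f(t)-\tilde f(t)\|_{k-1}\le C_T\|f_0-\tilde f_0\|_{k-1},
\end{equation}
where $C_T$ depends only on $k$, $T$ and their constants in \eqref{growth}. If $f_0$ is smooth and all its derivatives belong to every $X_n$, then $f$ is a smooth classical solution.
\end{theorem}

Taking for $U_0$ a step function and $f_0=M_{U_0}$, we obtain the following.

\begin{corollary}
Let $U_-$ and $U_+$ be any two states. The Riemann problem
$$f_0(x,v)=M_{U_-}(v)\ \text{ for } x<0,\qquad f_0(x,v)=M_{U_+}(v)\ \text{ for } x\ge0$$
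has a global solution which belongs to $X_k$ for every $k$. It is the only solution in $X_k$ if $k>7$.
\end{corollary}

The proof consists of two inequalities. Let $\Lambda$ be the logarithm of the supremum of $\|f\|_k$ on $[0,T]$, and let $\cH$ measure the relative entropy and the entropy dissipation on this interval. We show that
\begin{equation}\label{loop}
\cH\lesssim T\Lambda^{\frac12},\qquad \Lambda\lesssim T^{\frac23}\cH^{\frac43}.
\end{equation}
For the first one we weight the relative entropy by the reference temperature. This replaces \eqref{heat} by an entropy flux, and we spread the reference profile over a length that depends on $\Lambda$. The second one rests on a div-curl lemma localized at a length that depends on $\cH$. The argument closes because $\frac12\cdot\frac43<1$.

\begin{remark}
The temperature weight is the ballistic free energy, used for the Navier--Stokes--Fourier system in \cite{FN,CF}. The div-curl lemma for transport equations is a form of the interaction functionals of \cite{Tartar,Bony}, and the idea of combining such a functional with the entropy dissipation is due to Cercignani \cite{Cer95,Cer05}. For the use of the loss term in the one-dimensional pointwise bound, priority belongs to \cite{Zhu}. The new points here are the two quantitative estimates \eqref{loop} and the way they close each other. All the estimates we need are proved below.
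\end{remark}

\begin{remark}
The datum $f_0$ may be discontinuous, far from any Maxwellian, and zero on any bounded interval in $x$. The hypotheses are invariant under dilations of $x$, so the theorem holds for every Knudsen number. However, \eqref{growth} is not uniform in the fluid limit, and we do not expect its exponents to be sharp. We do not treat vacuum end states or the kernels $|v-v_*|^\gamma$ with $\gamma<1$.
\end{remark}

Section 2 collects the notation, the weighted estimates and the local theory. Section 3 proves the first inequality in \eqref{loop}. Section 4 contains the div-curl lemma and the collision estimates derived from it, and Section 5 a pointwise estimate for the gain term. In Section 6 we prove the second inequality in \eqref{loop} and deduce Theorem \ref{main}. The local theory is proved in the Appendix.

\section{Preliminaries}

\subsection{Notations and conventions}
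\begin{enumerate}
\item Constants denoted by $C$, or implicit in $\lesssim$, may depend on the exponents of the velocity weights, on $U_0$, and on upper bounds for $\|f_0\|_k$ and $H(f_0)$. Constants denoted by $C_f$ may also depend on $\sup_t\|f(t)\|_k$. They serve only to justify limits and to show that integrals are finite.

\item We write $\cT=\pa_t+v_1\pa_x$. The equation $\cT f=G$ means that, for every $(x,v)$, the function $t\mapsto f(t,x+tv_1,v)$ is locally Lipschitz with derivative $G(t,x+tv_1,v)$ for almost every $t$.

\item We split $Q(f,f)=Q^+(f,f)-\nu_f f$, where
$$Q^+(f,g)=\iint|v-v_*|f'g'_*\dd\sigma\dd v_*,\qquad \nu_f(v)=\int|w-v|f(w)\dd w,$$
and we also set
$$J_f(v)=\int|w_1-v_1|f(w)\dd w .$$
The form $Q^+$ is symmetric. The map $(v,v_*,\sigma)\mapsto(v',v'_*,\frac{v-v_*}{|v-v_*|})$ preserves $|v-v_*|$ and the measure $\mathrm{d}\sigma\dd v_*\dd v$.

\item The closed convex hull $\mathcal K$ of the range of $U_0$ is a compact set of states. We fix $A_0\ge1$ and $\beta\in(0,1]$ such that $M_U\le A_0e^{-2\beta|v|^2}$ for all $U\in\mathcal K$, and we define
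$$\omega(v)=e^2A_0e^{-\beta|v|^2},\qquad S=\{f>\omega\},\qquad g_\lambda=(f-\lambda\omega)_+\quad(\lambda\ge1).$$
Note that $\omega\omega_*=\omega'\omega'_*$. On $S$ we have $\log(f/M_U)\ge2+\beta|v|^2+\log(f/\omega)$, and hence
\begin{equation}\label{coer}
\eta(f|M_U)\ge\beta\,\one_S\,f\Big(\jp v^2+\log\frac f\omega\Big),\qquad U\in\mathcal K .
\end{equation}

\item We often use the following consequence of Duhamel's formula. If $\dot y+\nu y=G$ with $|G|\le a\nu+b$, where $a\ge0$ is a constant and $\nu,b\ge0$, then
\begin{equation}\label{ode}
|y(t)|\le\max\{|y(t_0)|,a\}+\int_{t_0}^tb .
\end{equation}
\end{enumerate}

\subsection{Expressions for the gain term}
The vectors $p=v'-v$ and $q=v'_*-v$ are orthogonal, and Carleman's representation \cite{Carleman} reads
\begin{equation}\label{carl}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(v+p)}{|p|}\int_{p^\perp}g(v+q)\dd q\dd p .
\end{equation}
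The measure in \eqref{carl} is $\pi^{-1}\delta(p\cdot q)\dd p\dd q$, so it is symmetric in $p$ and $q$. To check the constant, put $z=p+q=v_*-v$. The measure $\delta(p\cdot(z-p))\dd p$ is uniform on the sphere with diameter $[0,z]$ and has mass $\pi|z|$. We also record that
\begin{equation}\label{pyth}
|v+p|^2+|v+q|^2=|v|^2+|v+p+q|^2\ge|v|^2 ,
\end{equation}
and that, for $n>2$ and a plane $P$ at distance $d$ from the origin,
\begin{equation}\label{plane}
\int_P\jp w^{-n}\dd w=\frac{2\pi}{n-2}(1+d^2)^{1-\frac n2}.
\end{equation}

\subsection{Weighted estimates}
Estimates of the following type are familiar in the theory with polynomial weights; compare \cite{Carleman,GMM}.

\begin{lemma}\label{weights}
Let $\ell>6$. There are $\kappa\in(0,\frac12)$ and $\theta\in(0,1)$, depending on $\ell$, with the following property. Set $A_v=\{w:\jp w>\kappa\jp v\}$. Then for $f,g\ge0$ and $n>2$,
\begin{align}
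&2\jp v^\ell Q^+(f\one_{A_v^c},g)(v)\le\theta\|g\|_\ell\,\nu_f(v),\label{slow}\\
&Q^+(f\one_{A_v},g)(v)\lesssim\jp v^{2-n}\|f\|_n\int\frac{g(w)}{|w-v|}\dd w .\label{fast}
\end{align}
\end{lemma}

\begin{proof}
Suppose $v+p\notin A_v$. Then $|p|\ge(1-\kappa)\jp v$, and by \eqref{pyth} every point $w$ of the plane $v+p^\perp$ satisfies $\jp w^2\ge(1-\kappa^2)\jp v^2$. By \eqref{carl} and \eqref{plane}, the left-hand side of \eqref{slow} is at most
$$\frac{4}{\ell-2}(1-\kappa^2)^{1-\frac\ell2}(1-\kappa)^{-2}\|g\|_\ell\,\nu_f(v).$$
Since $\ell>6$, the constant is less than $1$ for small $\kappa$.

For \eqref{fast} we exchange the roles of $p$ and $q$ in \eqref{carl}. Let $P$ be a plane and let $w_0$ be its point closest to the origin. On $P\cap A_v$ we have $\jp w^2\gtrsim\jp v^2+|w-w_0|^2$, so that $\int_{P\cap A_v}\jp w^{-n}\lesssim\jp v^{2-n}$.
\end{proof}

\begin{corollary}
For $\ell>6$ and $f,g\ge0$ we have
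\begin{align}
&\jp v^\ell Q^+(f,f)\le\theta\|f\|_\ell\,\nu_f+C\|f\|_\ell^2,\label{w1}\\
&2\jp v^\ell Q^+(f,g)\le\theta\|g\|_\ell\,\nu_f+C\|f\|_{\ell+1}\|g\|_\ell,\label{w2}\\
&\|Q^+(f,g)\|_\ell\lesssim\|f\|_{\ell+1}\|g\|_\ell+\|f\|_\ell\|g\|_{\ell+1},\qquad \|\nu_gf\|_\ell\lesssim\|f\|_{\ell+1}\|g\|_\ell .\label{w3}
\end{align}
\end{corollary}

\begin{proof}
We use $\int\jp w^{-4}|w-v|^{-1}\dd w\lesssim\jp v^{-1}$. By symmetry,
\begin{equation}\label{split}
Q^+(f,f)\le2Q^+(f\one_{A_v^c},f)+Q^+(f\one_{A_v},f\one_{A_v}).
\end{equation}
By \eqref{fast} with $n=\ell$, the last term is $O(\jp v^{5-2\ell}\|f\|_\ell^2)$, and \eqref{w1} follows from \eqref{slow}. For \eqref{w2} we add \eqref{slow} and \eqref{fast} with $n=\ell+1$. By \eqref{pyth}, one of $v+p$ and $v+q$ lies in $A_v$, so \eqref{fast} also gives the first bound in \eqref{w3}. The second one follows from $\nu_g\lesssim\jp v\|g\|_\ell$.
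\end{proof}

\subsection{Local well-posedness}
\begin{proposition}\label{local}
Let $k>7$ and $0\le f_0\in X_k$.
\begin{enumerate}
\item There is a solution in $X_k$ on $[0,c_k/\|f_0\|_k]$, where $c_k>0$ depends only on $k$.
\item Any two solutions which are bounded in $X_k$ on $[0,T]$ satisfy \eqref{lip}, with a constant depending only on $k$, $T$ and these bounds.
\item Suppose that all derivatives of $f_0$ lie in every $X_n$, and that the solution is bounded in every $X_n$ on $[0,T]$. Then it is smooth on $[0,T]\times\R\times\R^3$.
\end{enumerate}
\end{proposition}

The proof is given in the Appendix.

\section{Balance laws and free energy estimates}

From here until the end of Section 6.1, $f_0$ is as in Theorem \ref{main}, $T\ge1$, and $f$ is a solution in $X_k$ on a closed interval $[0,T_1]$ with $T_1\le T$. We set
\begin{equation}\label{Lambda}
\Lambda:=\max\Big\{1,\ \log\sup_{0\le t\le T_1}\|f(t)\|_k\Big\}<\infty .
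\end{equation}

\subsection{Balance laws}
We measure the entropy dissipation by
$$D(t,x)=\iiint|v-v_*|\Big(\sqrt{f'f'_*}-\sqrt{ff_*}\Big)^2\dd\sigma\dd v_*\dd v .$$

\begin{lemma}\label{laws}
Let $\chi$ be a Lipschitz function on $\R$ with $\chi,\chi'\in L^1$. For $\psi\in\{1,v_1,v_2,v_3,|v|^2\}$,
\begin{equation}\label{cons}
\Big[\iint\chi\,\psi f\dd v\dd x\Big]_0^t=\int_0^t\iint\chi'\,v_1\psi f\dd v\dd x\dd s .
\end{equation}
If $\chi\ge0$, then also
\begin{equation}\label{ent}
\Big[\iint\chi f\log f\dd v\dd x\Big]_0^t+\int_0^t\int\chi D\dd x\dd s\le\int_0^t\iint\chi'\,v_1f\log f\dd v\dd x\dd s .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{w3} we have $|Q(f,f)|\le C_f\jp v^{1-k}$. All integrals in \eqref{cons} therefore converge absolutely, and \eqref{cons} follows from $\int\psi\,Q(f,f)\dd v=0$.

Let $f_\varepsilon=f+\varepsilon\jp v^{-k}$ with $0<\varepsilon<\frac12$. Then
$$\cT(f_\varepsilon\log f_\varepsilon)=(1+\log f_\varepsilon)\,Q(f,f).$$
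We have $|\log f_\varepsilon|\le C_f(|\log\varepsilon|+\log\jp v)$, and \eqref{w3} gives $|Q(f,f)-Q(f_\varepsilon,f_\varepsilon)|\le C_f\,\varepsilon\jp v^{1-k}$. The usual symmetrization and the inequality $(a-b)\log\frac ab\ge4(\sqrt a-\sqrt b)^2$ yield
$$\int(1+\log f_\varepsilon)\,Q(f,f)\dd v\le-D_\varepsilon+C_f\,\varepsilon|\log\varepsilon| ,$$
where $D_\varepsilon$ is the dissipation of $f_\varepsilon$. We integrate against $\chi$ and let $\varepsilon\to0$ by dominated convergence.
\end{proof}

\subsection{Free energy estimates}
\begin{proposition}\label{free}
There is a constant $C_1\ge1$ such that, with
\begin{equation}\label{defH}
\cH:=C_1T\Lambda^{\frac12},
\end{equation}
we have
\begin{equation}\label{Hbound}
\sup_{t\le T_1}H(f(t))+\sup_{t\le T_1}\iint\one_S\,f\Big(\jp v^2+\log\frac f\omega\Big)\dd v\dd x+\int_0^{T_1}\!\!\int D\dd x\dd t\le\cH .
\end{equation}
\end{proposition}

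\begin{proof}
Let $R=T\Lambda^{1/2}$, and let $U=(\varrho,u,\vartheta)$ be the convolution of $U_0$ with a standard nonnegative mollifier at scale $R$. Then $U$ takes values in $\mathcal K$. Since $U_0$ has finite total variation,
\begin{equation}\label{moll}
\|U'\|_{L^1}\lesssim1,\qquad\|U'\|_{L^\infty}\lesssim R^{-1},\qquad\|U-U_0\|_{L^1}\lesssim R .
\end{equation}
We define the free energy density and its flux by
$$e=\int\vartheta\,\eta(f|M_U)\dd v,\qquad\Phi=\int v_1\,\vartheta\,\eta(f|M_U)\dd v .$$
The reason for the factor $\vartheta$ is the identity
$$\vartheta\,\eta(f|M_U)=\vartheta f\log f+\tfrac12|v|^2f-(u\cdot v)f+\zeta f+\vartheta M_U,$$
where $\zeta=\frac12|u|^2-\vartheta-\vartheta\log\big(\varrho(2\pi\vartheta)^{-3/2}\big)$. Here the coefficient of $|v|^2f$ does not depend on $x$. Let $\chi\ge0$. We apply Lemma \ref{laws} with the weights $\chi\vartheta$, $\chi$, $\chi u$ and $\chi\zeta$, and obtain
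\begin{equation}\label{feq}
\Big[\int\chi e\dd x\Big]_0^t+\int_0^t\int\chi\vartheta D\dd x\dd s\le\int_0^t\int(\chi'\Phi+\chi\Sigma)\dd x\dd s,
\end{equation}
where
$$\Sigma=\int v_1\big(\vartheta'f\log f-(u'\cdot v)f+\zeta'f\big)\dd v+(\varrho\vartheta u_1)' .$$
No third moment appears in $\Sigma$.

We now estimate $\Sigma$. By \eqref{coer} on $S$, and by $f\le\omega$ outside $S$,
\begin{equation}\label{mom}
\int f\,(\jp v^2+\log_+f)\dd v\lesssim1+e .
\end{equation}
Distinguishing whether or not $f\le\jp v^{-12}$, we find $f\log_-f\lesssim\jp v^{-6}+f\log\jp v$. Hence
$$|v|f\log_-f\lesssim\jp v^{-5}+\jp v^2f .$$
Since $\log_+f\le\Lambda$, we also have
$$|v|f\log_+f\le\Lambda^{\frac12}f\,|v|(\log_+f)^{\frac12}\le\Lambda^{\frac12}f\,(|v|^2+\log_+f).$$
Therefore $|\Sigma|\lesssim\Lambda^{1/2}|U'|(1+e)$. For $0\le\chi\le1$, it follows from \eqref{moll} and the choice of $R$ that
\begin{equation}\label{Sigma}
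\int\chi|\Sigma|\dd x\lesssim\Lambda^{\frac12}+\frac1T\int\chi e\dd x .
\end{equation}

Next we take $\chi=e^{-|x|/L}$ with $L\ge1$. Since $\eta(f|M_U)\le C_f\jp v^{2-k}$, splitting the velocity integral at $|v|=L^{1/2}$ gives $|\Phi|\le L^{1/2}e+C_fL^{(6-k)/2}$. Thus
\begin{equation}\label{Phi}
\int|\chi'\Phi|\dd x\le L^{-\frac12}\int\chi e\dd x+C_fL^{\frac{6-k}2}.
\end{equation}
We insert \eqref{Sigma} and \eqref{Phi} into \eqref{feq}, apply Gronwall's inequality, and let $L\to\infty$. This yields
\begin{equation}\label{gron}
\sup_{t\le T_1}\int e(t)\dd x+\int_0^{T_1}\!\!\int D\dd x\dd t\lesssim\int e(0)\dd x+R .
\end{equation}

It remains to compare the two reference profiles. For states in $\mathcal K$,
$$\int\big|\eta(f|M_U)-\eta(f|M_{U_0})\big|\dd v\lesssim|U-U_0|\Big(1+\int\jp v^2f\dd v\Big).$$
At $t=0$, this and \eqref{moll} give $\int e(0)\dd x\lesssim H(f_0)+R\lesssim R$. At later times we also use \eqref{mom}, and obtain $H(f(t))\lesssim R+\int e(t)\dd x$. Together with \eqref{gron} and \eqref{coer}, this proves \eqref{Hbound}.
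\end{proof}

\section{A div-curl lemma and collision estimates}

\subsection{A localized div-curl lemma}
The following is the constant speed case of \cite[Lemma 4.1]{ZZ}, with the interaction kernel cut off at distance $r$. We set
$$a_r(z)=\sgn(z)\,\big(1-|z|/r\big)_+ .$$

\begin{lemma}\label{dc}
Let $I=[t_0,t_1]$. For $i=1,2$, let $\phi_i\ge0$ solve
$$\pa_t\phi_i+c_i\pa_x\phi_i=G_i$$
along every characteristic, where $c_i$ is a constant, $\phi_i(t_0)\in L^1(\R)$ and $G_i\in L^1(I\times\R)$. Then
\begin{equation}\label{dc1}
\begin{aligned}
2(c_1-c_2)\int_I\int\phi_1\phi_2\dd x\dd t={}&\Big[\iint a_r(x-y)\phi_1(x)\phi_2(y)\dd x\dd y\Big]_{t_0}^{t_1}\\
&+\frac{c_1-c_2}{r}\int_I\iint_{|x-y|<r}\phi_1(x)\phi_2(y)\dd x\dd y\dd t\\
&-\int_I\iint a_r(x-y)\big(G_1(x)\phi_2(y)+\phi_1(x)G_2(y)\big)\dd x\dd y\dd t .
\end{aligned}
\end{equation}
Moreover, for every $x_0\in\R$ and $c\in\R$,
\begin{equation}\label{dc2}
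2|c_1-c|\int_I\phi_1(t,x_0+ct)\dd t\le\|\phi_1(t_0)\|_{L^1}+\|\phi_1(t_1)\|_{L^1}+\|G_1\|_{L^1(I\times\R)} .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $(y_1,y_2)$, consider the function
$$t\mapsto a_r\big(y_1-y_2+(c_1-c_2)t\big)\,\phi_1(t,y_1+c_1t)\,\phi_2(t,y_2+c_2t).$$
It is Lipschitz apart from at most one jump. The jump occurs when the two characteristics meet, and equals $2\sgn(c_1-c_2)\phi_1\phi_2$. Away from the origin, $a_r'=-r^{-1}\one_{|z|<r}$. We apply the fundamental theorem of calculus and integrate in $(y_1,y_2)$. In the jump term we substitute $y_i=x-c_it$, which has Jacobian $|c_1-c_2|$. This proves \eqref{dc1}.

For \eqref{dc2} we argue in the same way with $\sgn\big(y_1-x_0+(c_1-c)t\big)\,\phi_1(t,y_1+c_1t)$, and integrate in $y_1$ only.
\end{proof}

\subsection{Collision estimates}
We apply the lemma to the truncations $g_\lambda$, which have finite mass by \eqref{Hbound}. Since $\omega$ does not depend on $(t,x)$, they satisfy the balance laws
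\begin{equation}\label{trunc}
\cT g_\lambda=\one_{\{f>\lambda\omega\}}\,Q(f,f).
\end{equation}
For an interval $I\subset[0,T_1]$, the source is bounded in $L^1$ by
$$\cR(I):=\int_I\iint\one_S\,|Q(f,f)|\dd v\dd x\dd t,\qquad\cR:=\cR([0,T_1]).$$
Our aim is to bound $\cR$ by a power of $\cH$ smaller than $2$. We choose the localization length
\begin{equation}\label{defr}
r:=T^{\frac23}\cH^{\frac13}.
\end{equation}
Since $\cH\ge T\ge1$, we have $r\ge T\ge1$.

\begin{lemma}\label{mass}
We have
$$m:=\sup_{t\le T_1}\ \sup_{y\in\R}\int_{|x-y|<r}\int f\dd v\dd x\lesssim r .$$
\end{lemma}

\begin{proof}
The quantity $m$ is finite because $f$ is bounded in $X_k$. Using $f\le\omega$ outside $S$, and the Cauchy--Schwarz inequality and \eqref{Hbound} on $S$, we get
$$\int_{|x-y|<2r}\int|v|f\dd v\dd x\le Cr+(2m\cH)^{\frac12}.$$
We apply \eqref{cons} with $\psi=1$ and $\chi=\min\{1,(2-|x-y|/r)_+\}$. This gives
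$$m\lesssim r+T+\frac Tr(m\cH)^{\frac12}.$$
Hence $m\lesssim r+T+T^2\cH/r^2\lesssim r$.
\end{proof}

\begin{proposition}\label{coll}
We have
\begin{equation}\label{Rbound}
\cR\lesssim T^{\frac23}\cH^{\frac43}.
\end{equation}
\end{proposition}

\begin{proof}
Write $g=g_1$, $W=\sqrt{ff_*}$ and $W'=\sqrt{f'f'_*}$. We introduce the number of collisions involving $S$ and the number of crossings,
\begin{align*}
\mathcal N&=\int_0^{T_1}\!\!\int\iint|v-v_*|\,(\one_Sf)\,f_*\dd v_*\dd v\dd x\dd t,\\
\mathcal C&=\int_0^{T_1}\!\!\int\iint|v_1-v_{*1}|\,g\,g_*\dd v_*\dd v\dd x\dd t .
\end{align*}
Both are finite, since $\mathcal C\le\mathcal N\le C_fT\cH$. We bound each of $\cR$, $\mathcal N$, $\mathcal C$ by the next one, in cyclic order.

\textbf{(A). Estimate for $\cR$.} We have $|W'^2-W^2|\le(W'-W)^2+2W|W'-W|$. Multiplying by $\one_S(v)|v-v_*|$ and using the Cauchy--Schwarz inequality and \eqref{Hbound}, we obtain
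\begin{equation}\label{stepA}
\cR\le\cH+2(\cH\mathcal N)^{\frac12}.
\end{equation}
In particular $\cR<\infty$.

\textbf{(B). Estimate for $\mathcal N$.} We claim that
\begin{equation}\label{point}
(\one_Sf)f_*\le4(\one_Sf)\,\omega_*+4\,\omega\,(\one_Sf)_*+4(W'-W)^2+\tfrac{16}3\big(g'g'_*+g'\omega'_*+\omega'g'_*\big).
\end{equation}
If $f_*\le4\omega_*$, the first term on the right suffices. If $f_*>4\omega_*$ and $f\le4\omega$, the second one does. In the remaining case,
$$W^2>16\,\omega\omega_*=16\,\omega'\omega'_* .$$
If $W'\le W/2$, then $W^2\le4(W'-W)^2$. If $W'>W/2$, then $\omega'\omega'_*<W'^2/4$, and so
$$W'^2\le(g'+\omega')(g'_*+\omega'_*)\le g'g'_*+g'\omega'_*+\omega'g'_*+\tfrac14W'^2 .$$
Since $W^2<4W'^2$ in this case, the claim follows.

We multiply \eqref{point} by $|v-v_*||\sigma_1|=|v_1'-v'_{*1}|$ and integrate in all variables. The left-hand side gives $\mathcal N/2$, because $\int|\sigma_1|\dd\sigma=\frac12$. After the collisional change of variables, the term $g'g'_*$ gives a multiple of $\mathcal C$. The terms containing $\omega$ are bounded by a multiple of $\int_0^{T_1}\iint\one_S\jp vf\le T\cH$, and the term $(W'-W)^2$ is bounded by the dissipation. Therefore
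\begin{equation}\label{stepB}
\mathcal N\lesssim\mathcal C+T\cH .
\end{equation}

\textbf{(C). Estimate for $\mathcal C$.} By \eqref{trunc}, for almost every $(v,v_*)$ we may apply \eqref{dc1} to $\phi_1=g(\cdot,\cdot,v)$ and $\phi_2=g(\cdot,\cdot,v_*)$, with speeds $v_1$ and $v_{*1}$. We multiply by $\sgn(v_1-v_{*1})$ and integrate in $(v,v_*)$. In each term on the right, one factor $g$ is integrated over an interval of length $2r$ and contributes at most $m$. For the middle term we first use $|v_1-v_{*1}|\le|v|+|v_*|$. Since $\iint\jp vg\dd v\dd x\le\cH$, we get
$$2\,\mathcal C\le2m\cH+\frac{2T}rm\cH+2m\cR .$$
By Lemma \ref{mass} and $T\le r$, this implies
\begin{equation}\label{stepC}
\mathcal C\lesssim r(\cH+\cR).
\end{equation}

From \eqref{stepA}, \eqref{stepB} and \eqref{stepC} we conclude that
$$\cR\lesssim\cH+(r\cH)^{\frac12}(\cH+\cR)^{\frac12}.$$
As $\cR$ is finite and $r\ge1$, this gives $\cR\lesssim r\cH$, which is \eqref{Rbound}.
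\end{proof}

\begin{remark}
Without the localization, $m$ would be replaced by the total mass of $g$, and the same argument would give only $\cR\lesssim\cH^2$. This is exactly the power at which \eqref{loop} fails to close.
\end{remark}

The second part of Lemma \ref{dc} controls the flux of $g_\lambda$ through every line, whatever its speed.

\begin{proposition}\label{flux}
For $\lambda>1$, every interval $I\subset[0,T_1]$ and every $(x,v)$,
\begin{equation}
\int_IJ_{g_\lambda}(t,x+tv_1,v)\dd t\le\frac{\cH}{\log\lambda}+\cR(I).
\end{equation}
\end{proposition}

\begin{proof}
Where $g_\lambda>0$ we have $\log(f/\omega)>\log\lambda$. Hence \eqref{Hbound} gives $\iint g_\lambda(t)\dd v\dd x\le\cH/\log\lambda$. We apply \eqref{dc2} to $\phi_1=g_\lambda(\cdot,\cdot,w)$ with $c_1=w_1$ and $c=v_1$, and integrate in $w$.
\end{proof}

\section{Pointwise estimates for the gain term}

The div-curl lemma controls $J_f$, which vanishes on pairs of particles with the same first velocity component. The gain term involves the full relative speed. We show that the difference can be absorbed by the loss term.

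\begin{lemma}\label{trans}
Let $h\ge0$ be a bounded function of $v$ and let $0<\varepsilon<1$. Then
\begin{equation}
Q^+(h,h)(v)\le(\sup h)\big(3\varepsilon\,\nu_h(v)+6\varepsilon^{-2}J_h(v)\big).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, $Q^+(h,h)$ is at most twice the part of \eqref{carl} where $|q|\le|p|$. We cover this part by three regions, and normalize $\sup h=1$.

Where $|p_1|>|p|/2$, we bound $h(v+q)$ by $1$. The variable $q$ ranges over a disc of area $\pi|p|^2$, so the contribution is at most
$$2\int_{|p_1|>|p|/2}|p|\,h(v+p)\dd p\le4J_h(v).$$

Where $|p_1|\le|p|/2$ and $|q_1|\le\varepsilon|p|$, we again bound $h(v+q)$ by $1$. The projection of $(1,0,0)$ onto $p^\perp$ has length at least $\sqrt3/2$. Thus $q$ lies in a rectangle with sides $2|p|$ and $4\varepsilon|p|/\sqrt3$, and the contribution is at most $\frac{16}{\pi\sqrt3}\varepsilon\nu_h(v)\le3\varepsilon\nu_h(v)$.

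Where $|q_1|>\varepsilon|p|$, we bound $h(v+p)$ by $1$ and integrate first in $p\in q^\perp$. This variable lies in a disc of radius $|q_1|/\varepsilon$, so the contribution is at most
$$2\varepsilon^{-2}\int\frac{q_1^2}{|q|}\,h(v+q)\dd q\le2\varepsilon^{-2}J_h(v).\qedhere$$
\end{proof}

In the next proposition, the level $\lambda$ multiplies only the collision frequency. This is essential: we shall take $\lambda$ exponentially large in $\cH$, and it must not affect the length of the time steps.

\begin{proposition}\label{gain}
There are constants $\theta_1\in(0,1)$ and $C_2\ge1$ such that, for all $f\ge0$ with $\|f\|_k\le F$, all $\lambda\ge1$ and all $\delta>0$,
\begin{equation}
\jp v^kQ^+(f,f)\le\Big(\theta_1F+\frac{C_2\lambda^2}{\delta}\Big)\nu_f+\delta F+C_2F\,J_{g_\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $v$, and take $\kappa$, $\theta$ and $A=A_v$ from Lemma \ref{weights} with $\ell=k$. We write $f=f_\lambda+g_\lambda$ with $f_\lambda=\min\{f,\lambda\omega\}$. By \eqref{split},
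$$Q^+(f,f)\le2Q^+(f\one_{A^c},f)+Q^+(g_\lambda\one_A,g_\lambda\one_A)+2Q^+(f_\lambda\one_A,f).$$
We multiply by $\jp v^k$. By \eqref{slow}, the first term is then at most $\theta F\nu_f$.

For the second term we note that $g_\lambda\one_A\le\kappa^{-k}\jp v^{-k}F$, and apply Lemma \ref{trans} with $3\varepsilon\kappa^{-k}=\frac{1-\theta}2$. This gives the bound
$$\tfrac{1-\theta}2F\nu_f+CF\,J_{g_\lambda}.$$

For the third term we use \eqref{fast} with $n=k+2$, noting that $\|f_\lambda\|_{k+2}\lesssim\lambda$. For any $s>0$ we obtain the bound
$$C\lambda\int\frac{f(w)}{|w-v|}\dd w\le C\lambda\big(s^{-2}\nu_f(v)+2\pi s^2F\big).$$
We choose $s$ so that $2\pi C\lambda s^2=\delta$. The proposition follows with $\theta_1=\frac{1+\theta}2$.
\end{proof}

\section{Proof of the global well-posedness results}

\subsection{Closing the a priori estimates}
\begin{proposition}\label{sup}
We have $\Lambda\lesssim T^{2/3}\cH^{4/3}$.
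\end{proposition}

\begin{proof}
We fix the parameters
$$\varepsilon_0=\frac{1-\theta_1}6,\qquad\delta=\frac{\varepsilon_0}T,\qquad\log\lambda=\frac{C_2\cH}{\varepsilon_0},\qquad K=\frac{C_2\lambda^2}\delta .$$
We divide $[0,T_1]$ into $n\le1+C_2\cR/\varepsilon_0$ consecutive intervals $I$, on each of which $C_2\cR(I)\le\varepsilon_0$.

Let $I=[t_0,t_1]$ be one of these intervals, and let $F=\sup_{t\in I}\|f(t)\|_k$. For fixed $(x,v)$, the function $y(t)=\jp v^kf(t,x+tv_1,v)$ satisfies, by Proposition \ref{gain},
$$0\le\dot y+\nu_fy\le(\theta_1F+K)\nu_f+F\big(\delta+C_2J_{g_\lambda}\big).$$
By Proposition \ref{flux} and our choice of parameters, the integral of $\delta+C_2J_{g_\lambda}$ along the characteristic over $I$ is at most $3\varepsilon_0$. We apply \eqref{ode} and take the supremum over $t\in I$ and $(x,v)$. This yields
$$F\le\max\big\{\|f(t_0)\|_k,\ \theta_1F+K\big\}+\frac{1-\theta_1}2F .$$
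Since $F$ is finite, it follows that
$$F\le\max\Big\{2\|f(t_0)\|_k,\ \frac{2K}{1-\theta_1}\Big\}.$$
Iterating over the $n$ intervals, we obtain
$$\sup_{t\le T_1}\|f(t)\|_k\le2^n\max\Big\{\|f_0\|_k,\ \frac{2K}{1-\theta_1}\Big\}.$$
Therefore $\Lambda\lesssim1+\cR+\cH+\log T$, and the conclusion follows from \eqref{Rbound}.
\end{proof}

We substitute \eqref{defH} into Proposition \ref{sup} and find
$$\Lambda\lesssim T^{\frac23}\big(T\Lambda^{\frac12}\big)^{\frac43}=T^2\Lambda^{\frac23}.$$
Since $\Lambda$ is finite, we arrive at
\begin{equation}\label{final}
\Lambda\lesssim T^6,\qquad\cH\lesssim T^4,
\end{equation}
with constants independent of $T$ and $T_1$.

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{local}, there is a unique maximal solution in $X_k$, defined on an interval $[0,T_*)$. If $T_*<\infty$, then $\|f(t)\|_k\to\infty$ as $t\to T_*$. But \eqref{final}, applied with $T=1+T_*$ and arbitrary $T_1<T_*$, bounds $\|f(t)\|_k$ on $[0,T_*)$. Hence $T_*=\infty$.

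The bounds \eqref{growth} follow from \eqref{Hbound} and \eqref{final} with $T_1=t$ and $T=1+t$. The estimate \eqref{lip} then follows from Proposition \ref{local}(2). If $f_0\in X_n$ for every $n$, we apply what we have proved with each $n>7$ in place of $k$. By uniqueness the solutions coincide, so $f$ is locally bounded in time in every $X_n$. Proposition \ref{local}(3) now gives the smoothness assertion. \qed

\appendix
\section{Proof of Proposition \ref{local}}

We write $Q(g,h)=Q^+(g,h)-\frac12(\nu_gh+\nu_hg)$ for the symmetric bilinear collision operator. In this appendix, norms of functions of time are suprema over the time interval considered.

\textbf{(A). Existence.} Let $K=\|f_0\|_k$. Starting from $f^{(0)}=0$, we define nonnegative functions by solving
$$\cT f^{(j+1)}+\nu_{f^{(j)}}f^{(j+1)}=Q^+(f^{(j)},f^{(j)}),\qquad f^{(j+1)}(0)=f_0$$
along the characteristics. If $\|f^{(j)}\|_k\le2K$ on $[0,\tau]$, then \eqref{w1} and \eqref{ode} give
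$$\|f^{(j+1)}\|_k\le\max\{K,2\theta K\}+CK^2\tau\le2K,$$
provided that $K\tau$ is small in terms of $k$. The differences $h^{(j)}=f^{(j+1)}-f^{(j)}$ vanish at $t=0$ for $j\ge1$ and satisfy
$$\cT h^{(j)}+\nu_{f^{(j)}}h^{(j)}=2Q^+(f^{(j)},h^{(j-1)})-Q^+(h^{(j-1)},h^{(j-1)})-\nu_{h^{(j-1)}}f^{(j)} .$$
We use \eqref{w2} and \eqref{w3} with $\ell=k-1>6$, and then \eqref{ode}. This gives
$$\|h^{(j)}\|_{k-1}\le(\theta+CK\tau)\|h^{(j-1)}\|_{k-1}.$$
For small $K\tau$ the sequence thus converges in $X_{k-1}$, uniformly in time. Its limit is a solution with $\|f\|_k\le2K$.

\textbf{(B). Stability.} Let $\ell>6$, and let $g\ge0$ satisfy $\|g\|_{\ell+1}\le K$ on $[0,T]$. Suppose that $h$ is bounded in $X_\ell$ and solves
$$\cT h=2Q(g,h)+G .$$
On an interval $[t_0,t_0+\tau]$, the estimates \eqref{w2}, \eqref{w3} and \eqref{ode} give
$$\|h\|_\ell\le\|h(t_0)\|_\ell+(\theta+CK\tau)\|h\|_\ell+\tau\|G\|_\ell .$$
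We take $\tau$ with $CK\tau\le\frac{1-\theta}2$ and iterate, which yields
\begin{equation}\label{lin}
\|h\|_\ell\le C(\ell,K,T)\big(\|h(0)\|_\ell+\|G\|_\ell\big)\qquad\text{on }[0,T].
\end{equation}
For two solutions $f,\tilde f$, we apply this with $h=f-\tilde f$, $g=\frac12(f+\tilde f)$, $G=0$ and $\ell=k-1$. This proves part (2).

\textbf{(C). Smoothness.} For $z=(y,c)\in\R\times\R^3$ with $|z|\le1$, define
$$(\tau_zf)(t,x,v)=f(t,x+y+tc_1,v+c),\qquad\Delta_z=\tau_z-1 .$$
The operators $\tau_z$ commute with each other and with $\cT$, are uniformly bounded on each $X_n$, and satisfy $\tau_zQ(f,g)=Q(\tau_zf,\tau_zg)$. Hence
$$\Delta_zQ(f,g)=Q(\Delta_zf,\tau_zg)+Q(f,\Delta_zg).$$
It follows that $h=\Delta_{z_1}\cdots\Delta_{z_j}f$ solves $\cT h=2Q(g,h)+G$ with $g=\frac12(f+\tau_{z_1}\cdots\tau_{z_j}f)\ge0$. Here $G$ is a finite sum of terms $Q(h_1,h_2)$, where $h_1$ and $h_2$ are translates of differences of $f$ of orders less than $j$, which together use each $z_i$ once. By \eqref{w3}, \eqref{lin} and induction on $j$,
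$$\|\Delta_{z_1}\cdots\Delta_{z_j}f\|_\ell\le C(j,\ell,T,f)\,|z_1|\cdots|z_j|\qquad\text{for all }j\ge1,\ \ell>6 .$$
Thus all derivatives of $f$ in $(x,v)$ exist and are bounded in every $X_n$ on $[0,T]$. The time derivatives are then obtained successively from $\pa_tf=-v_1\pa_xf+Q(f,f)$. \qed

\end{document}
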